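\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\def\proof{{Proof.}\hspace{7pt}}
\def\endofproof{\hfill{$\Box$}\\}

\begin{document}

\title{Superpolynomial lower bounds for consecutive Betti numbers\\
and the Buchsbaum--Eisenbud--Horrocks problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
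Let $M$ be a nonzero finitely generated module of grade $r$ over a noetherian local ring. We show that for all large $k$, any $k+1$ consecutive terms of the sequence of Betti numbers $\beta_0(M),\dots,\beta_r(M)$ include one of size at least $\exp(\frac25k^{1/3})$. No grading, no restriction on the characteristic and no finiteness of projective dimension is assumed.

The Buchsbaum--Eisenbud--Horrocks conjecture predicts $\beta_i(M)\ge\binom ri$ over a regular ring. The syzygy theorem gives a linear bound in each homological degree. Walker's theorem gives an exponential bound for the sum, without saying where the large terms lie. Our bound is superpolynomial and applies in every part of the resolution. It does not prove the conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

The simplest module of finite length over a regular local ring of dimension $r$ is the residue field. It is resolved by the Koszul complex, with Betti numbers $\binom ri$. Buchsbaum and Eisenbud \cite{BE}, and Horrocks \cite{Ha}, asked whether any other nonzero module $M$ of finite length can do better. The expected answer,
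\begin{equation}\label{BEH}
 \beta_i(M)\ \ge\ \binom ri\qquad(0\le i\le r)\,,
\end{equation}
is the {\bf Buchsbaum--Eisenbud--Horrocks conjecture}.

The conjecture is known for modules with extra structure. These include multigraded modules \cite{Ch,Sa}, quotients by ideals in the linkage class of a complete intersection \cite{HU}, modules killed by the square of the maximal ideal \cite{Cg}, and graded modules of small regularity \cite{Er}.

For arbitrary modules, the results in the literature are of two kinds. The syzygy theorem of Evans and Griffith \cite{EG} controls every $\beta_i$, but its bounds are linear in $r$. Walker \cite{Wa} proved the sharp bound $\sum_i\beta_i\ge2^r$ away from characteristic two. Characteristic two was treated in \cite{VW}, and for complexes in \cite{V}; in other characteristics the analogue for complexes fails \cite{IW}. A bound on the sum, however, can be met by two adjacent terms. It leaves open that all other Betti numbers are of linear size.

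\begin{table}[h]
\begin{center}
\begin{tabular}{c|c|c}
 & {\bf range of degrees} & {\bf lower bound}\\ \hline
 syzygy theorem \cite{EG} & any one degree & linear in $r$\\
 total rank theorem \cite{Wa,VW} & all degrees together & $2^r$\\
 theorem \ref{main} below & any $k+1$ consecutive degrees & $\exp(\frac25k^{1/3})$
\end{tabular}
\end{center}
\caption{{\bf Lower bounds for Betti numbers} of arbitrary modules of finite length.}
\end{table}

Our purpose is to show that a resolution has no long thin stretch. For fixed $A$, a run of Betti numbers that are all at most $r^A$ has length $O((\log r)^3)$, wherever it is placed between the degrees $0$ and $r$.

This falls short of (\ref{BEH}) in two respects. The bound is not exponential, and it concerns the largest term of a run and not a prescribed term.

Several ingredients are adapted from earlier work. Testing a free complex against a sheaf with prescribed cohomology, and the construction of such sheaves from products of projective lines, are due to Eisenbud and Schreyer \cite{ES}. Erman \cite{Er} applied their theory to (\ref{BEH}) in the graded case. Frobenius was used to carry that theory beyond projective space in \cite{IMW}. Our passage from local to global annihilation is an argument of Brian\c con--Skoda type, as in \cite{LT}. Proposition \ref{envelope} is a local version of the orthogonality of approximate Zariski decompositions \cite{BDPP}.

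Section \ref{plan} explains the argument informally and section \ref{results} states the results. The remaining sections contain the proofs.

\section{The setting and plan}\label{plan}

Rings are commutative and noetherian. The Betti numbers $\beta_i(M)$ of a finitely generated module over a local ring are the ranks of the terms of its minimal free resolution $(F,\partial)$. The \emph{grade} of $M$ is the maximal length of a regular sequence in its annihilator. We write $I_t(\partial)$ for the ideal of $t\times t$ minors, $\ell$ for length, and $e(\fa)$ for Hilbert--Samuel multiplicity.

\subsection{Elementary divisors}

After blowing up enough ideals, each $\partial_j$ has a Smith normal form near every point. Its largest elementary divisor defines a divisor $\lambda_j$ on the blow-up. We use exactness of the resolution to show that
$$
 \lambda_j\ \le\ \rk(\partial_i)\cdot\lambda_i
$$
for all $i,j$ between $1$ and $r$. Suppose that the Betti numbers in a run of length $k$ are at most $B$. Then the $\lambda_j$ in that run differ by a factor of at most $B$, so they can double only about $\log_2B$ times. This yields a degree $i$ at which $\lambda_i$ is nearly maximal among its roughly $k/\log B$ neighbours.

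\subsection{The rank inequality}

From the maps near $\partial_i$ we form a complex $G$ in which the identity of $F_i$ is a cycle. We restrict it to a base of dimension $d\approx k/\log B$ and multiply the identity by sections of a test bundle. The cohomology of the twists of this bundle is governed by a polynomial $P$ whose roots we may choose freely in $[0,d]$.

The identity survives a fixed positive amount of twisting, so the number of classes obtained is measured by $P$ slightly to the right of $d$. All these classes die after $d$ units of twisting, so their number is at most $\rk G$ times the size of $P$ on $[0,d]$. For a Chebyshev polynomial the two values differ by a factor exponential in $\sqrt d$. Thus $\log B\gtrsim\sqrt{k/\log B}$, which accounts for the exponent $1/3$.

\section{Statement of the main results}\label{results}

\begin{theorem}[consecutive Betti numbers]\label{main}
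There is an absolute constant $k_0$ with the following property. Let $M\ne0$ be a finitely generated module of grade $r$ over a local ring. If $k\ge k_0$ and $0\le a\le r-k$, then
$$
 \max\{\beta_a(M),\beta_{a+1}(M),\dots,\beta_{a+k}(M)\}\ \ge\ \exp\big(\tfrac25\,k^{1/3}\big)\,.
$$
\end{theorem}

This follows from propositions \ref{resolutions} and \ref{segment bound}; the deduction is at the end of section \ref{final}. The situation of (\ref{BEH}) is the case of a module of finite length over a regular local ring of dimension $r$.

\begin{theorem}[many large Betti numbers]\label{many}
There is an absolute constant $t_0$ such that, for $M$ as above and $t\ge t_0$, at least $\lfloor r/(16t^3)\rfloor$ of the numbers $\beta_0(M),\dots,\beta_r(M)$ are at least $\exp(t)$.
\end{theorem}

To obtain this from theorem \ref{main}, take $k=\lceil(5t/2)^3\rceil$. Then $k+1\le16t^3$ for large $t$, and we apply the theorem to disjoint runs of $k+1$ indices.

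\paragraph{Remark.} For fixed $0<\varepsilon<1/3$ and large $r$, at least $\lfloor r^{1-3\varepsilon}/16\rfloor$ Betti numbers are at least $\exp(r^\varepsilon)$, and they are spread over the whole range of degrees.

\section{Segments of free resolutions}

We first record the properties of a resolution that the proof uses. Unlike exactness, they survive base change.

\subsection{Segments}

\begin{definition}[segment]
A \emph{segment} of length $k$ over a local ring $(R,\fm)$ is a complex of finite free modules
$$
 F_k\xrightarrow{\partial_k}F_{k-1}\longrightarrow\cdots\xrightarrow{\partial_1}F_0
$$
together with integers $\rho_1,\dots,\rho_k\ge1$ such that
\begin{itemize}
\item[(S1)] $\rho_j+\rho_{j+1}=\rk F_j$ for $0<j<k$;
\item[(S2)] $I_{\rho_j+1}(\partial_j)=0$, and $I_{\rho_j}(\partial_j)$ is $\fm$-primary, for all $j$;
\item[(S3)] for all $i,j$ and every $\rho_i\times\rho_i$ minor $\delta$ of $\partial_i$, there is a map $h:F_{j-1}\to F_j$ with $\partial_jh\,\partial_j=\delta\,\partial_j$.
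\end{itemize}
\end{definition}

\begin{proposition}\label{resolutions}
Let $M\ne0$ be a module of finite length over a local ring $R$ of depth at least $r\ge1$, with minimal resolution $F$. For $k\ge1$ and $0\le a\le r-k$, the complex $F_{a+k}\to\cdots\to F_a$ is a segment.
\end{proposition}

\proof
On the punctured spectrum $F$ is split exact. Hence $\partial_j$ has constant rank $\rho_j$ there, where $\rho_1=\beta_0$ and $\rho_j+\rho_{j+1}=\beta_j$. The ideal $I_{\rho_j+1}(\partial_j)$ has finite length, so it vanishes because the depth is positive. The ideal $I_{\rho_j}(\partial_j)$ contains a power of $\fm$.

Let $1\le i\le r$, and let $\delta=\det A$ for a $\rho_i\times\rho_i$ submatrix $A$ of $\partial_i$. (If $\rho_i=0$, put $\delta=1$.) Extend the adjugate of $A$ by zeros to a map $h:F_{i-1}\to F_i$. Each entry of $\delta\partial_i-\partial_ih\partial_i$ is the determinant of $A$ bordered by a row and a column of $\partial_i$, and so is zero. Thus $\delta-\partial_ih$ induces a map from $C=\coker\partial_i$ to $F_{i-1}$. Its composite with the projection to $C$ is multiplication by $\delta$.

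Free modules have no local cohomology in degrees below $r$. It follows that $\delta$ kills $H^{i-1}_\fm(C)$. It also follows that $H^{i-1}_\fm(C)\simeq H^0_\fm(M)=M$, since $C$ is the $(i-1)$-st syzygy of $M$. So $\delta M=0$.

In particular $\delta$ is not a unit. Hence $\rho_i\ge1$ and (S2) holds. Moreover, multiplication by $\delta$ is null-homotopic on $F$, say $\delta=\partial h'+h'\partial$. Composing with $\partial_j$ gives (S3).
\endofproof

\paragraph{Remark.} The annihilation of Ext and local cohomology by such minors is classical; see \cite{Wg}. What we need from it is that the minors of one differential control all the others, in higher as well as in lower degrees.

\subsection{Models and divisors}\label{models}

\begin{definition}[admissible ring]
An \emph{admissible ring} is a complete normal local domain $(O,\fm)$ of characteristic $p>0$ and dimension $d=n+1\ge2$, with algebraically closed residue field $\kappa$. We fix a coefficient field $\kappa\subset O$.
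\end{definition}

The appendix shows that it suffices to treat segments over admissible rings. We fix one until the end of section \ref{inequality}.

A \emph{model} is the normalized blow-up $Y\to\Spec O$ of an $\fm$-primary ideal. It is an isomorphism away from the closed fibre, whose components $E_l$ are prime divisors and are projective of dimension $n$ over $\kappa$. Coherent sheaves on $Y$ therefore have no cohomology above degree $n$. Any two models are dominated by a third, and we identify Cartier divisors with their pullbacks.

If $\fa$ is $\fm$-primary or the unit ideal, then $\fa\cO_Y=\cO_Y(-D_\fa)$ on a suitable model. Let $\mathcal D$ be the group of differences $D_\fa-D_\fb$, ordered by comparing coefficients. It is closed under minima, and hence under maxima, because
$$
 \min(D_\fa-D_\fb,\ D_{\fa'}-D_{\fb'})=D_{\fa\fb'+\fa'\fb}-D_{\fb\fb'}\,.
$$
We call $\Lambda\in\mathcal D$ \emph{positive} if $\ord_l\Lambda>0$ for every component $E_l$.

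For an $\fm$-primary ideal $\fb$, the line bundle $L=\cO_Y(-D_\fb)$ is globally generated. Put
$$
 \deg_\fb\Lambda=\sum_l\ord_l\Lambda\cdot(L^n\cdot E_l)\,.
$$
This does not depend on the model, and $\deg_\fb D_\fb=e(\fb)$ by \cite{Ra}. So
\begin{equation}\label{measure}
 \nu_\fb(A)=\frac1{e(\fb)}\sum_{l\in A}\ord_lD_\fb\cdot(L^n\cdot E_l)
\end{equation}
is a probability measure on the set of components.

By a \emph{block} with entry $g$ we mean a complex $\cO\xrightarrow{g}\cO$ placed in two adjacent degrees.

\begin{proposition}[normal form]\label{normal form}
Let $F$ be a segment over $O$, and let $Y$ be a model on which all nonzero ideals $I_t(\partial_j)$ are invertible. Put
$$
 \lambda_j=D_{I_{\rho_j}(\partial_j)}-D_{I_{\rho_j-1}(\partial_j)}\ \in\ \mathcal D\,.
$$
\begin{itemize}
\item Over each local ring of $Y$, the complex $F$ is a direct sum of blocks and of free modules in the degrees $0$ and $k$. The entries of the blocks belonging to $\partial_j$ divide a local equation of $\lambda_j$, and one of them is such an equation.
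\item Each $\lambda_i$ is positive, and $\lambda_j\le\rho_i\lambda_i$ for all $i,j$.
\end{itemize}
\end{proposition}

\proof
Work over a local ring of $Y$, which is a domain. The ideal $I_1(\partial_j)$ is principal, so one entry $g_1$ generates it. Clearing its row and column leaves a matrix $\partial'$ with $I_t(\partial_j)=g_1I_{t-1}(\partial')$. By induction $\partial_j$ is diagonal in suitable bases, with nonzero entries $g_1\mid g_2\mid\dots\mid g_{\rho_j}$. The last entry is a local equation of $\lambda_j$.

For $0<j<k$, both $\ker\partial_j$ and the saturation of the image of $\partial_{j+1}$ are direct summands of $F_j$. The second lies in the first, and their ranks agree by (S1), so they coincide. The diagonal forms therefore combine to give the stated decomposition.

In diagonal form, (S3) shows that $g_{\rho_j}$ divides every $\rho_i\times\rho_i$ minor of $\partial_i$. Hence
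$$
 \lambda_j\ \le\ D_{I_{\rho_i}(\partial_i)}\ \le\ \rho_i\lambda_i\,.
$$
The middle term is positive by (S2).
\endofproof

\subsubsection{Examples}

\paragraph{The Koszul complex.} For the Koszul complex on a system of parameters generating $\fb$, every $\lambda_j$ equals $D_\fb$. In general $\lambda_j$ is only a difference of two such divisors. The next section deals with this.

\section{Approximation of divisors by ideals}

We use the following theorem of Cutkosky \cite{Cu}. Let $(\fa_t)_{t\ge1}$ be $\fm$-primary ideals with $\fa_s\fa_t\subset\fa_{s+t}$ in an analytically unramified local ring $O$ of dimension $d$. Then the two limits in
\begin{equation}\label{volume}
 \lim_{t\to\infty}\frac{d!\,\ell(O/\fa_t)}{t^d}\ =\ \lim_{t\to\infty}\frac{e(\fa_t)}{t^d}
\end{equation}
exist and are equal.

\begin{proposition}\label{envelope}
For every positive $\Lambda\in\mathcal D$ there are an $\fm$-primary ideal $\fb$ and an integer $m\ge1$ such that
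$$
 m\Lambda\le D_\fb\qquad\mbox{and}\qquad\deg_\fb(m\Lambda)\ge\tfrac34\,e(\fb)\,.
$$
\end{proposition}

\proof
Let $\Lambda$ be defined on the normalized blow-up of $\mathfrak c$. There $\cO(-D_{\mathfrak c})$ is ample, so $\cO(\Lambda-D_\fn)$ is globally generated for some power $\fn$ of $\mathfrak c$. Choose an integer $C$ with $D_\fn\le C\Lambda$.

Apply (\ref{volume}) to the ideals $\fa_t=H^0(\cO(-t\Lambda))\subset O$, and call the limit $v$. Since $\fa_{Ct}$ lies in the integral closure of $\fn^t$, we have $v>0$.

Fix a large integer $K$. Choose $\mu$ so large that, with $m=K\mu$ and $\fa=\fa_m$,
$$
 e(\fa)\le(1+K^{-2})\,v\,m^d\,.
$$
Put $\fb=\fa\,\fn^\mu$, and pass to a model on which $\fa$ is also invertible. We have $m\Lambda\le D_\fa\le D_\fb\le(1+C/K)D_\fa$. The last inequality says that $\fa^{K+C}$ lies in the integral closure of $\fb^K$. Therefore
\begin{equation}\label{upper e}
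 e(\fb)\le(1+C/K)^d(1+K^{-2})\,v\,m^d\,.
\end{equation}

We now estimate in two ways, for $t\to\infty$, the length
$$
 N_t=\ell\Big(H^0(\cO(-tD_\fa))\big/H^0(\cO(-tD_\fa-t\mu\Lambda))\Big)\,.
$$
The numerator contains $\fa^t$, and the denominator lies in $\fa_{t(m+\mu)}$. Thus
$$
 N_t\ \ge\ \frac{t^d}{d!}\big(v(m+\mu)^d-e(\fa)\big)+o(t^d)
 \ \ge\ \frac{t^d}{d!}\,v\,m^d\Big(\frac dK-\frac1{K^2}\Big)+o(t^d)\,.
$$
On the other hand, regard $\Lambda$ as a projective scheme over $\kappa$. For $0\le j<t\mu$ the line bundle
$$
 \cO(j\Lambda-t\mu D_\fn)=\cO(\Lambda-D_\fn)^{j}\otimes\cO(-D_\fn)^{t\mu-j}
$$
is globally generated. It therefore has a section vanishing at no associated point of $\Lambda$. Multiplication by this section embeds $\cO_\Lambda(-tD_\fa-j\Lambda)$ into $\cO_\Lambda(-tD_\fb)$. Hence
$$
 N_t\ \le\ \sum_{j<t\mu}h^0\big(\cO_\Lambda(-tD_\fa-j\Lambda)\big)
 \ \le\ t\mu\,h^0\big(\cO_\Lambda(-tD_\fb)\big)
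 \ =\ \frac{t^d}{n!}\,\mu\deg_\fb\Lambda+o(t^d)\,,
$$
by asymptotic Riemann--Roch for a globally generated line bundle.

Comparing the two estimates gives $\deg_\fb(m\Lambda)\ge(1-1/K)\,v\,m^d$. Since $C$ does not depend on $K$, this and (\ref{upper e}) prove the claim for large $K$.
\endofproof

\section{Test bundles and the rank inequality}\label{inequality}

Fix an $\fm$-primary ideal $\fb$ and a model $Y$ on which it is invertible. Write $E=D_\fb$ and $L=\cO_Y(-E)$. Since $\kappa$ is infinite, $\fb$ has a reduction generated by $n+1$ elements. These generate $L$ and define a proper morphism
$$
 \psi:Y\to\PP^n_O\,,\qquad\psi^*\cO(1)=L\,.
$$
Its fibres are finite away from $\PP^n_\kappa$, and also over the generic point of $\PP^n_\kappa$. Consequently:
\begin{itemize}
\item[($*$)] the higher direct images under $\psi$ of any coherent sheaf are supported on a proper closed subset of $\PP^n_\kappa$.
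\end{itemize}

\subsection{Test bundles}

Let $\varpi:(\PP^1)^n\to\mathrm{Sym}^n\PP^1=\PP^n$ be the quotient map. It is finite and flat, and $\varpi^*\cO(1)=\cO(1,\dots,1)$.

\begin{definition}[test bundles, after \cite{ES}]
For $b\in\mathbb Z^n$ and $s\in\mathbb Z$ put
$$
 \cE_b=\varpi_*\cO(-b_1,\dots,-b_n)\,,\qquad\cF_s=\psi^*(\cE_b(s))\,.
$$
The $\cF_s$ are vector bundles on $Y$, and $\cF_{s+1}=\cF_s(-E)\subset\cF_s$.
\end{definition}

\begin{proposition}\label{cohomology}
Let $T\to\infty$, and let $b$ and $s$ vary with $|s-b_i|=O(T)$ for all $i$.
\begin{itemize}
\item[(a)] Let $\mathcal M$ be a fixed coherent sheaf supported on the closed fibre of $Y$, with length $m_l$ at the generic point of $E_l$. If $j$ is the number of indices $i$ with $b_i>s$, then
$$
 h^j(\mathcal M\otimes\cF_s)=\Big(\sum_lm_l\,(L^n\cdot E_l)\Big)\prod_i|s-b_i|+O(T^{n-1})\,.
$$
For all other $j$ we have $h^j(\mathcal M\otimes\cF_s)=O(T^{n-1})$.
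\item[(b)] Let $\mathcal I$ be any fixed coherent sheaf on $Y$. If all $s-b_i$ are sufficiently large, then $H^1(\mathcal I\otimes\cF_s)$ has length $O(T^{n-1})$.
\end{itemize}
\end{proposition}

\proof
First let $\mathcal N$ be a coherent sheaf on $X=(\PP^1_\kappa)^n$, and let $c\in\mathbb Z^n$ have entries $O(T)$. If the support of $\mathcal N$ has dimension at most $t$, then $h^j(\mathcal N(c))=O(T^t)$. This follows by induction on $t$. Indeed, changing $c_i$ by one changes $h^j$ by at most the total cohomology of a twist of $\mathcal N|_H$, where $H$ is a fibre of the $i$-th projection containing no associated point of $\mathcal N$.

If $\mathcal N$ has rank $e$, there is a map $\cO(-c_0,\dots,-c_0)^e\to\mathcal N$ which is generically an isomorphism. So $h^j(\mathcal N(c))=e\,h^j(\cO(c))+O(T^{n-1})$, and $h^j(\cO(c))$ is given by the K\"unneth formula.

For (a), the Leray spectral sequence and ($*$) let us replace $\mathcal M$ by $\psi_*\mathcal M$, with an error $O(T^{n-1})$. This sheaf is killed by a power of $\fm$. Through $\kappa\subset O$ it is a coherent sheaf on $\PP^n_\kappa$, of rank $\sum_lm_l(L^n\cdot E_l)$. By the projection formula, the cohomology of $\psi_*\mathcal M\otimes\cE_b(s)$ is that of $(\varpi^*\psi_*\mathcal M)(s-b_1,\dots,s-b_n)$. This proves (a).

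For (b), the group $H^1(\psi_*\mathcal I\otimes\cE_b(s))$ is zero by Serre vanishing on $(\PP^1_O)^n$. The group $H^0(R^1\psi_*\mathcal I\otimes\cE_b(s))$ has length $O(T^{n-1})$ by ($*$).
\endofproof

\subsection{The rank inequality}

Let $G$ be a bounded complex of finite free $O$-modules in homological degrees $\ge0$, and let $u\in G_0$. For a power $q$ of $p$, write $G^{[q]}$ and $u^{[q]}$ for the result of raising all matrix entries and coordinates to the $q$-th power. Write $\cH_j^{[q]}$ for the homology sheaves of $G^{[q]}\otimes\cO_Y$.

\begin{proposition}\label{rank inequality}
Let $\sigma>0$ and $0<x\le1$, and let $A$ be a set of components of the closed fibre. Assume that for every $q$:
\begin{itemize}
\item[(i)] the ideal sheaf $\cO_Y(-\lceil q\sigma\rceil E)$ kills $\cH^{[q]}_j$ for $1\le j\le n$, and kills the class of $u^{[q]}$ in $\cH^{[q]}_0$;
\item[(ii)] for $l\in A$, every function that kills this class at the generic point of $E_l$ has order at least $xq\sigma\ord_lE$ there.
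\end{itemize}
Let $P(s)=\prod_{i=1}^n(s-a_i)$ with $0<a_i<d$. Let $\Delta_j$ be the set of $s\in[0,d]$ for which exactly $j$ of the $a_i$ exceed $s$. Then
\begin{equation}\label{key}
 \nu_\fb(A)\int_d^{d+x}P(s)\,ds\ \le\ \sum_{j=0}^n\rk G_{j+1}\int_{\Delta_j}|P(s)|\,ds\,.
\end{equation}
\end{proposition}

\proof
Put $T=\lceil q\sigma\rceil$, $S=dT$ and $b_i=\lfloor a_iT\rfloor$. Consider the hypercohomology groups
$$
 V_s=\mathbb H^0(Y,G^{[q]}\otimes\cF_s)\,,
$$
with the maps $V_{s+1}\to V_s$ induced by inclusion. Let $U\subset V_S$ be the image of $H^0(\cF_S)$ under multiplication by $u^{[q]}$. We bound $\ell(U)$ from both sides as $q\to\infty$.

\emph{Step 1: $U$ maps to zero in $V_0$.} The hypercohomology spectral sequence gives a natural filtration
$$
 V_s=\mathrm{Fil}^0\supset\dots\supset\mathrm{Fil}^{n+1}=0\,,
$$
whose $j$-th quotient is a subquotient of $H^j(Y,\cH_j^{[q]}\otimes\cF_s)$. By (i), the map $V_S\to V_{S-T}$ sends $U$ into $\mathrm{Fil}^1$. Also by (i), each map $V_{s+T}\to V_s$ sends $\mathrm{Fil}^j$ into $\mathrm{Fil}^{j+1}$ for $1\le j\le n$. Since $S=(n+1)T$, the claim follows.

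\emph{Step 2: the upper bound.} By step 1, $U$ lies in the image of $\mathbb H^{-1}(G^{[q]}\otimes\cF_0/\cF_S)$. Filter $\cF_0/\cF_S$ with quotients $\cO_E\otimes\cF_s$, and filter $G^{[q]}$ by its terms. Proposition \ref{cohomology}(a) gives
\begin{align*}
 \ell(U)\ &\le\ \sum_{s=0}^{S-1}\sum_{j=0}^n\rk G_{j+1}\cdot h^j(\cO_E\otimes\cF_s)\\
 &=\ e(\fb)\,T^{d}\sum_{j=0}^n\rk G_{j+1}\int_{\Delta_j}|P|+O(T^n)\,.
\end{align*}

\emph{Step 3: the lower bound.} Let $\mathcal I$ be the ideal sheaf of functions having order at least $\ord_lE$ along $E_l$ for all $l\in A$, and put $\mathcal M=\cO_Y/\mathcal I$. Put $W_t=H^0(\cF_{S+t})$, so that $W_0\supset W_1\supset\cdots$. Let $N$ be the kernel of $W_0\to U$.

A section in $N$ maps to zero in $\cH_0^{[q]}\otimes\cF_S$. By (ii), as a section of $\cF_S$ it vanishes to order at least $xq\sigma\ord_lE$ along each $E_l$ with $l\in A$. Hence, for $t+1\le xq\sigma$, the restriction map
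$$
 W_t\to H^0(\mathcal M\otimes\cF_{S+t})
$$
kills both $W_{t+1}$ and $N\cap W_t$. Its image is therefore a quotient of $(W_t+N)/(W_{t+1}+N)$.

Its cokernel embeds in $H^1(\mathcal I\otimes\cF_{S+t})$. This has length $O(T^{n-1})$ by proposition \ref{cohomology}(b), which applies because $a_i<d$. Summing over $t$ and using proposition \ref{cohomology}(a) and (\ref{measure}), we find
$$
 \ell(U)\ \ge\ e(\fb)\,\nu_\fb(A)\,T^d\int_d^{d+x}P+O(T^n)\,.
$$
Divide both bounds by $e(\fb)T^d$ and let $q\to\infty$.
\endofproof

\begin{corollary}\label{chebyshev}
Under the assumptions (i) and (ii),
$$
 \max_{1\le j\le d}\rk G_j\ \ge\ \frac{x\,\nu_\fb(A)}{110\,d^{3/2}}\,\exp\big(2\sqrt{xd}\big)\,.
$$
\end{corollary}

\proof
Inequality (\ref{key}) is unchanged when $P$ is multiplied by a positive constant. So we may take $P(s)=\mathsf T_n(2s/d-1)$, where $\mathsf T_n$ is the Chebyshev polynomial. Its roots lie in $(0,d)$ and $|P|\le1$ on $[0,d]$. Thus the right side of (\ref{key}) is at most $d\max_{1\le j\le d}\rk G_j$.

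For $0\le t\le1$, the inequality $\operatorname{arsinh}y\ge y-y^3/6$ and $d\ge2$ give
$$
 P(d+t)=\cosh\big(2n\operatorname{arsinh}\sqrt{t/d}\big)\ \ge\ \tfrac12\exp\big(2\sqrt{td}-2\big)\,.
$$
On the interval $x(1-d^{-1/2})\le t\le x$ we have $2\sqrt{td}\ge2\sqrt{xd}-2$. Integrate over this interval and use $2\exp(4)<110$.
\endofproof

\subsubsection{Examples}

\paragraph{Equality for the Koszul complex.} Let $G$ be the Koszul complex on a system of parameters generating $\fb$. The assumptions hold with $u=1$, $\sigma=x=1$ and $A$ the set of all components. Take $a_i=i$ and put $Q(s)=\int_s^{s+1}P$. Then (\ref{key}) reads
$$
 Q(d)\ \le\ \sum_{j=1}^d(-1)^{j-1}\binom dj\,Q(d-j)\,.
$$
This is an equality, because the $d$-th difference of a polynomial of degree $d-1$ vanishes.

\section{Lower bounds for segments}\label{final}

\subsection{The identity as a cycle}

Let $F$ be a segment over an admissible ring of dimension $d$, and let $d\le i\le k-d$. Form the two complexes
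$$
 C=(F_{i-d}^*\to\dots\to F_i^*)\,,\qquad C'=(F_{i+d}\to\dots\to F_i)\,,
$$
both placed in degrees $d,\dots,0$. Put $G=C\otimes C'$, and let $u\in G_0=F_i^*\otimes F_i$ be the identity.

\begin{proposition}\label{identity}
Let $Y$ be a model as in proposition \ref{normal form} on which $\fb$ is invertible, and put $E=D_\fb$. Assume that $\lambda_j\le\sigma E$ for $i-d<j\le i+d$, and that $\ord_l\lambda_i\ge x\sigma\ord_lE$ for all $l\in A$. Then $(G,u)$ satisfies the assumptions (i) and (ii) of proposition \ref{rank inequality}.
\end{proposition}

\proof
Work over a local ring of $Y$, and let $f$ be a local equation of $\lceil q\sigma\rceil E$. Pull back the decomposition of proposition \ref{normal form} along Frobenius. Each of $C^{[q]}$ and $C'^{[q]}$ becomes a direct sum of free modules in the degrees $0$ and $d$, and of blocks whose entries divide $f$.

Multiplication by $f$ is null-homotopic on such a block, and hence on its tensor product with any complex. The remaining summands of $G^{[q]}$ lie in the degrees $0$, $d$ and $2d$. So $f$ kills the homology in the degrees $1,\dots,d-1$.

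In the adapted basis of $F_i$ we have $u^{[q]}=\sum_\epsilon\epsilon^*\otimes\epsilon$. Every basis vector $\epsilon$ is the target of a block of $\partial_{i+1}$ or the source of a block of $\partial_i$. In the first case $\epsilon$ lies in a block of $C'^{[q]}$. In the second, $\epsilon^*$ lies in a block of $C^{[q]}$. So $fu^{[q]}$ is a boundary, which proves (i).

Now let $\epsilon$ be the source of a block of $\partial_i$ whose entry $g$ is a local equation of $\lambda_i$. Then $\epsilon^*$ generates a summand $\cO/(g^q)$ of $H_0(C^{[q]})$, and $\epsilon$ generates a free summand of $H_0(C'^{[q]})$. The class of $u^{[q]}$ thus projects to a generator of a summand $\cO/(g^q)$ of $H_0(G^{[q]})$. This proves (ii).
\endofproof

\subsection{The choice of the degree}

\begin{proposition}\label{segment bound}
There is an absolute constant $k_0$ such that every segment of length $k\ge k_0$ over a local ring of dimension at least $k$ has a term of rank at least $\exp(\frac25k^{1/3})$.
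\end{proposition}

\proof
Let $B$ be the largest rank, and assume that $\ln B<\frac25k^{1/3}$. Put
$$
 \gamma=\lfloor\log_2B\rfloor+1\,,\qquad d=\Big\lfloor\frac{k-1}{2(\gamma+1)}\Big\rfloor\,,\qquad c=\lceil k/2\rceil\,.
$$
Then $2^\gamma>B$ and $d<k$. Since $\frac54\ln2>0.86$, for $k$ larger than an absolute constant we have
\begin{equation}\label{d large}
 \sqrt d\ \ge\ 0.9\,k^{1/3}\,.
\end{equation}
By proposition \ref{reduction} we may assume that the ring is admissible of dimension $d$.

Every $j$ with $|j-c|\le(\gamma+1)d$ satisfies $1\le j\le k$. For these $j$ define positive integers $w_j$, and then a positive divisor $\Lambda\in\mathcal D$, by
$$
 w_j=2^{\,\gamma+1-\lfloor|j-c|/d\rfloor}\,,\qquad\Lambda=\max_jw_j\lambda_j\,.
$$
By proposition \ref{normal form} we have $\lambda_j\le B\lambda_c$. If $|j-c|\ge\gamma d$, then $w_j\le2^{-\gamma}w_c$, so $w_j\lambda_j$ is strictly smaller than $w_c\lambda_c$ along every component. The maximum is therefore attained only at indices with $|j-c|<\gamma d$.

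Choose $\fb$ and $m$ as in proposition \ref{envelope}. Pass to a model carrying all these divisors, and put $E=D_\fb$. The function $l\mapsto\ord_l(m\Lambda)/\ord_lE$ is at most $1$, and its mean for $\nu_\fb$ is at least $\frac34$. It is thus at least $\frac12$ on a set of measure at least $\frac12$. Sort the components in this set by an index attaining the maximum. We obtain an index $i$ with $|i-c|<\gamma d$ and a set $A$ of components such that
$$
 \nu_\fb(A)\ge\frac1{2k}\,,\qquad mw_i\ord_l\lambda_i\ge\tfrac12\ord_lE\quad(l\in A)\,.
$$

Put $\sigma=2/(mw_i)$. For $|j-i|\le d$ the weight $w_j$ is defined and is at least $w_i/2$. Hence
$$
 \lambda_j\ \le\ \frac{E}{mw_j}\ \le\ \sigma E\,,
$$
while $\ord_l\lambda_i\ge\frac14\sigma\ord_lE$ on $A$. So proposition \ref{identity} and corollary \ref{chebyshev} apply with $x=\frac14$.

For $j\le d$ the module $G_j$ is a sum of at most $d+1$ modules of rank at most $B^2$. We obtain
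$$
 (d+1)B^2\ \ge\ \frac{\exp(\sqrt d)}{880\,k\,d^{3/2}}\,,
$$
and therefore
$$
 \sqrt d\ \le\ 2\ln B+\tfrac72\ln k+\ln880\ <\ 0.8\,k^{1/3}+\tfrac72\ln k+\ln880\,.
$$
This contradicts (\ref{d large}) once $k$ exceeds an absolute constant.
\endofproof

\paragraph{Proof of theorem \ref{main}.} Localize at a minimal prime of the support of $M$. The localized module is nonzero of finite length, the localized ring has depth at least $r$, and no Betti number increases. By proposition \ref{resolutions}, the terms in degrees $a,\dots,a+k$ of the new minimal resolution form a segment. The ring has dimension at least $r\ge k$, so proposition \ref{segment bound} applies.
\endofproof

\appendix

\section{Appendix: Reduction to positive characteristic}

We use Hochster's theorem \cite[Theorem 8.4.1]{BH} in the following form. Suppose that a finite system of polynomial equations over $\mathbb Z$, in variables $X_1,\dots,X_d$ and further variables, has a solution in a $d$-dimensional local ring containing a field, with the $X_i$ forming a system of parameters. Then it has such a solution in a $d$-dimensional local ring of prime characteristic.

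\begin{proposition}\label{reduction}
Let $d\ge2$. If a segment exists over a local ring $R$ of dimension greater than $d$, then a segment with the same ranks exists over an admissible ring of dimension $d$.
\end{proposition}

\proof
Segments are preserved by any local homomorphism under which the maximal ideal extends to an ideal primary to the maximal ideal. If the residue characteristic is $p>0$, then $\dim R/pR\ge d$, and we pass to a $d$-dimensional quotient of $R/pR$.

Otherwise $R$ contains $\mathbb Q$. Pass to a $d$-dimensional quotient and choose a system of parameters $x_1,\dots,x_d$. An ideal is $\fm$-primary exactly when it contains a power of each $x_i$ and each of its generators has a power in $(x_1,\dots,x_d)$. Fix exponents for which this holds for the ideals in (S2), and introduce variables for the coefficients and for the maps in (S3). The definition of a segment with the given ranks then becomes a finite system of equations over $\mathbb Z$. Hochster's theorem yields a segment over a $d$-dimensional local ring of prime characteristic.

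In either case, pass next to a complete flat local extension with algebraically closed residue field, whose maximal ideal is generated by the old one. Divide by a minimal prime of maximal dimension, and normalize. The result is admissible of dimension $d$, and each step preserves segments.
\endofproof

\begin{thebibliography}{99}

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem{BE} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).

\bibitem{Cg} S.-T.~Chang, \emph{Betti numbers of modules of exponent two over regular local rings}, J. Algebra 193 (1997).

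\bibitem{Ch} H.~Charalambous, \emph{Betti numbers of multigraded modules}, J. Algebra 137 (1991).

\bibitem{Cu} S.~D.~Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. 264 (2014).

\bibitem{ES} D.~Eisenbud and F.-O.~Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. 22 (2009).

\bibitem{Er} D.~Erman, \emph{A special case of the Buchsbaum--Eisenbud--Horrocks rank conjecture}, Math. Res. Lett. 17 (2010).

\bibitem{EG} E.~G.~Evans and P.~Griffith, \emph{The syzygy problem}, Ann. of Math. 114 (1981).

\bibitem{Ha} R.~Hartshorne, \emph{Algebraic vector bundles on projective spaces: a problem list}, Topology 18 (1979).

\bibitem{HU} C.~Huneke and B.~Ulrich, \emph{The structure of linkage}, Ann. of Math. 126 (1987).

\bibitem{IMW} S.~B.~Iyengar, L.~Ma and M.~E.~Walker, \emph{Lim Ulrich sequences and Boij--S\"oderberg cones of sheaves on projective varieties}, Forum Math. Sigma 11 (2023).

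\bibitem{IW} S.~B.~Iyengar and M.~E.~Walker, \emph{Examples of finite free complexes of small rank and small homology}, Acta Math. 221 (2018).

\bibitem{LT} J.~Lipman and B.~Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981).

\bibitem{Ra} C.~P.~Ramanujam, \emph{On a geometric interpretation of multiplicity}, Invent. Math. 22 (1973).

\bibitem{Sa} L.~Santoni, \emph{Horrocks' question for monomially graded modules}, Pacific J. Math. 141 (1990).

\bibitem{V} K.~VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.

\bibitem{VW} K.~VandeBogert and M.~E.~Walker, \emph{The total rank conjecture in characteristic 2}, Duke Math. J. (2025).

\bibitem{Wa} M.~E.~Walker, \emph{Total Betti numbers of modules of finite projective dimension}, Ann. of Math. 186 (2017).

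\bibitem{Wg} H.-J.~Wang, \emph{On the Fitting ideals in free resolutions}, Michigan Math. J. 41 (1994).

\end{thebibliography}

\end{document}
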